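# Weighted Bergman projections on domains of finite type: all real exponents, sharp ranges, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every smooth bounded pseudoconvex domain of finite type, the Bergman projection with weight $(-\rho)^r$ satisfies $L^p$-Sobolev or Lipschitz estimates exactly when the unweighted projection does. Here $r>-1$ is any real number and $\rho$ is any defining function. This gives the full range of estimates on finite type domains in $\mathbb C^2$, on convex domains of finite type, and on several other classes. It answers a question of Charpentier, Dupain and Mounkaila. We also exhibit a real-analytic pseudoconvex domain of finite type in $\mathbb C^3$ whose Bergman and Szegő projections are unbounded on $L^p$ for every $p\ne2$.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^n$, $n\ge2$, is a bounded pseudoconvex domain of finite D'Angelo type with $C^\infty$ boundary $M$, and $\delta$ is the distance to $M$. We write $P_\omega$ for the orthogonal projection of $L^2(\omega)=L^2(\Omega,\omega\,dV)$ onto its holomorphic subspace, and $P=P_1$.

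The space $L^p_k(\delta^\beta)$ consists of the functions whose derivatives of order at most $k$ lie in $L^p(\Omega,\delta^\beta dV)$. The space $\Lambda_\alpha$ is the Hölder–Zygmund space on $\overline\Omega$. We say that $P_\omega$ is *bounded on* $X$ if $\|P_\omega f\|_X\lesssim\|f\|_X$ for $f\in X\cap L^2(\omega)$.

### Previous results

For $\omega=(-\rho)^r$, real exponents have been treated on strictly pseudoconvex domains; see [Li, En]. On weakly pseudoconvex domains, the best results I know are the following.

* Bonami and Grellier [BG] proved Sobolev and Lipschitz estimates in $\mathbb C^2$ for integers $r\ge0$. Chang and Li [CL] extended them to decoupled domains.
* Charpentier, Dupain and Mounkaila [CDM1, Theorem 1.1] treated rational $r\geq0$ and special defining functions. They proved boundedness on $L^p_k(\delta^\beta)$ for $1<p<\infty$ and $-1<\beta<p(r+1)-1$, and on $\Lambda_\alpha$ for $\alpha<1/\mathrm{type}(\Omega)$. Their domains are two-dimensional, convex, decoupled, or of Levi rank at least $n-2$.
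* In [CDM2] they allowed any defining function, for rational $r\ge0$, $\beta=r$ and $\alpha<1$. This covers Levi rank at least $n-2$ and certain convex domains. For $p=2$ it covers all domains of finite type.
* On convex domains, [CDM3, CD3] allow an additional positive $C^1$ factor in the weight, for rational $r\ge0$, $k=0$, $-1<\beta\le r$ and $\alpha\le1/\mathrm{type}(\Omega)$.

The remark after Theorem 1.2 of [CDM1] asks whether the results extend to all $r\in(-1,\infty)$ and to all defining functions.

### New results

Let $r>-1$ be real. A *weight of order $r$* is a function
$$\omega=\eta\cdot v(-\rho),$$
where $\rho$ is any smooth defining function, $\eta\in C^\infty(\overline\Omega)$ is strictly positive, and $v$ is measurable with $C^{-1}t^r\le v(t)\le Ct^r$.

**Theorem A.** There is an interval $I(\Omega)\subset[1,\infty]$, containing $2$ and invariant under $p\mapsto p'$, such that the following hold for every $r>-1$ and every weight $\omega$ of order $r$.

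1. Let $1\le p<\infty$, let $k\ge0$ be an integer, and suppose
$$-1<\beta<p(r+k+1)-1.\tag{1}$$
Then $P_\omega$ is bounded on $L^p_k(\delta^\beta)$ if and only if $p\in I(\Omega)$.
2. If $1<p<\infty$ and (1) fails, then $P_\omega$ is not bounded on $L^p_k(\delta^\beta)$.
3. For each $\alpha>0$, $P_\omega$ is bounded on $\Lambda_\alpha$ if and only if $I(\Omega)=[1,\infty]$.
4. If the Szegő projection is bounded on $L^p(M)$, then $p\in I(\Omega)$.

In particular, an exponent $p\in(1,\infty)$ lies in $I(\Omega)$ exactly when $P$ is bounded on $L^p(\Omega)$. The estimates with $p=2$ hold on every domain of finite type.

**Corollary B.** Suppose that $n=2$, or that $\Omega$ is convex, lineally convex, or has locally diagonalizable Levi form. The last class includes decoupled domains and domains of Levi rank at least $n-2$. Let $\omega$ be a weight of any real order $r>-1$. Then $P_\omega$ is bounded on $\Lambda_\alpha$ for every $\alpha>0$. For $1<p<\infty$, it is bounded on $L^p_k(\delta^\beta)$ if and only if (1) holds.

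*Proof.* On these domains $P$ is bounded on $\Lambda_{1/2}$, by [NRSW], [MS], [CD2] and [CD1] respectively. So $I(\Omega)=[1,\infty]$ by part 3 of Theorem A. ∎

This answers both questions of [CDM1], removes the restriction on $\alpha$, and gives the exact range of $\beta$. Rough factors are also allowed.

**Theorem C.** Let $\omega$ be a weight of order $r$ and let $\theta>0$ on $\overline\Omega$. Suppose either that $X=L^p_k(\delta^\beta)$, with $1\le p<\infty$, (1) and $\theta\in C^k(\overline\Omega)$, or that $X=\Lambda_\alpha$ and $\theta\in\Lambda_\gamma$ for some $\gamma>\alpha$. If $P_\omega$ is bounded on $X$, then so is $P_{\theta\omega}$.

Finally, Corollary B does not extend to all domains of finite type, even without a weight.

**Theorem D.** For $n\ge3$, the domain
$$\Omega_*=\{|z_1|^8+|z_1|^2|z_2|^4+|z_2|^8+|z_3|^2+\dots+|z_n|^2<1\}$$
is bounded, pseudoconvex and of finite type, with smooth real-analytic boundary, and $I(\Omega_*)=\{2\}$. Thus its Bergman and Szegő projections are unbounded on $L^p$ for every $p\ne2$, and its Bergman projection is bounded on no $\Lambda_\alpha$.

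The earlier examples of $L^p$ irregularity that I know are nonsmooth, unbounded, not pseudoconvex, or of infinite type. See the introduction of [CM] for references.

**Method and credit.** The restriction to rational $r$ in [CDM1] comes from lifting to a smooth Hartogs domain. We instead reduce to the boundary, where the weight becomes an elliptic pseudodifferential operator, as in Engliš [En]. Koenig [Ko] also used the Poisson operator to compare Bergman and Szegő projections. We show that iterated commutators with the boundary projection gain derivatives, in the spirit of Beals [Be]. We then change the inner product by the Kerzman–Stein identity [KS].

## 2. Standard tools

**Pseudodifferential operators and Besov spaces** [Ta, Tr]. Let $\Psi^m$ be the class of operators of order $m$ and type $(1,0)$ on $M$, and let $H^s=H^s(M)$. Scalar operators act on vectors componentwise. An arbitrary operator on $\mathcal D'(M)=\bigcup_sH^s$ has *order $\le m$* if it is bounded $H^s\to H^{s-m}$ for all real $s$.

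Let $J=(1+\mathcal L)^{1/2}$, where $\mathcal L\ge0$ is the Laplace–Beltrami operator of $M$. Fix a smooth real function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\Delta_{-1}=0$, $\Delta_0=\chi(J)$, and
$$\Delta_j=\chi(2^{-j}J)-\chi(2^{1-j}J)\quad(j\ge1),\qquad \widetilde\Delta_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1}\quad (j\ge0).$$
Then $\widetilde\Delta_j\Delta_j=\Delta_j$, and $\Delta_i\widetilde\Delta_j=0$ for $|i-j|\ge3$. The family $\chi(2^{-j}J)$ is bounded in $\Psi^0$, and $2^{jm}\Delta_j$ is bounded in $\Psi^m$ for each $m$. For $G$ in a bounded subset of $\Psi^m$, $1\le p\le\infty$, and all $N$,
$$\|\Delta_iG\Delta_j\|_{p\to p}\lesssim_N2^{jm-N|i-j|}.\tag{2}$$

The Besov space $B^s_p=B^s_{p,p}(M)$ has norm $\|(2^{js}\|\Delta_ju\|_p)_j\|_{\ell^p}$. We have $B^s_2=H^s$, and for $\alpha>0$ the space $B^\alpha_\infty$ is the Hölder–Zygmund space of $M$. Operators in $\Psi^m$ map $B^s_p$ to $B^{s-m}_p$. The inclusion $B^{s'}_p\subset B^s_p$ is compact for $s'>s$. Since $\dim M=2n-1$,
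$$H^{s+n}\subset B^s_p\subset H^{s-n},\qquad H^n\subset L^p(M)\subset H^{-n}.\tag{3}$$

**Poisson operators** [BM, Gr, LM]. Use the gradient lines of $\rho$ to identify a collar of $M$ with $M\times[0,t_0]$, where $t=-\rho$. Write $f_t=f(\cdot,t)$. Let $Q:\mathcal D'(M)\to C^\infty(\Omega)$ have a kernel smooth on $\Omega\times M$, and set $Q_tu=(Qu)_t$. We call $Q$ a *Poisson operator of order $m$* if, for all integers $N,l\ge0$,
$$\{t^N\partial_t^lQ_t:0<t\le t_0\}\ \text{ is bounded in }\Psi^{m+l-N}.\tag{4}$$

The harmonic extension operator $E$ has the following properties.

* It is a Poisson operator of order $0$, and $E_t\to I$ as $t\to0$.
* It maps $\mathcal D'(M)$ bijectively onto the harmonic functions bounded by a power of $1/\delta$.
* For $s\ge0$, it maps $H^{s-1/2}$ isomorphically onto the harmonic functions in the $L^2$-Sobolev space $W^s(\Omega)$.
* The operator $E^*E$ is classical of order $-1$, and $E^{-1}\partial_{\bar z_j}E\in\Psi^1$.

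**Subellipticity** [Ca, KN; St, Chapter 3]. Let $\mathcal N$ be the $\bar\partial$-Neumann operator on $(0,1)$-forms. There is $\varepsilon\in(0,\frac14]$ such that, for all $s\ge0$, the operators
$$\bar\partial^*\mathcal N:W^s_{(0,1)}(\Omega)\to W^{s+2\varepsilon}(\Omega),\qquad P:W^s(\Omega)\to W^s(\Omega)\tag{5}$$
are bounded. Moreover $f-Pf=\bar\partial^*\mathcal N\bar\partial f$ whenever $f,\bar\partial f\in L^2$. Theorems A and C use finite type only through (5).

## 3. Reduction to the boundary

Fix a weight $\omega$ of order $r$. In this section $(X,p,s)$ denotes one of the following triples:

* $X=L^p_k(\delta^\beta)$, with $1\le p<\infty$ and (1), and $s=k-\sigma$, where $\sigma=(\beta+1)/p$;
* $X=\Lambda_\alpha$, $p=\infty$ and $s=\alpha>0$.

Condition (1) says that $0<\sigma<r+k+1$. We write $Q^*\omega$ for the map $f\mapsto Q^*(\omega f)$.

**Lemma 1.** We have $X\subset L^1(\omega)$. If $Q$ is a Poisson operator of order $m$, then the operators
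$$Q:B_p^{s+m}\to X,\qquad Q^*\omega:X\to B_p^{s+r+1-m}$$
are bounded.

*Proof.* Replacing $Q$ by $QJ^{-m}$, we may assume $m=0$. The kernel of $Q$ is smooth outside the collar, so only the collar matters. There $\omega\,dV=b_t\,v(t)\,dS\,dt$ with $b$ smooth and positive. We must estimate $Qu$ and
$$Tf=\int_0^{t_0}Q_t^*(b_tf_t)\,v(t)\,dt.$$
Below, $N$ is arbitrarily large. By (2) and (4), for $l\geq0$,
$$\|\Delta_jQ_t^*(b_tg)\|_p\lesssim2^{-jl}(1+2^jt)^{-N}\sup_i2^{il}\|\Delta_ig\|_p.\tag{6}$$
For integer $l$, the supremum is at most $C\|g\|_{W^{l,p}(M)}$. Set
$$F_f(t)=\sum_{l=0}^k\|\partial_t^lf_t\|_{W^{k-l,p}(M)}.$$
Again by (2) and (4),
$$F_{Qu}(t)\lesssim\sum_j2^{jk}(1+2^jt)^{-N}\|\Delta_ju\|_p.\tag{7}$$

*The Sobolev case.* The norm of $f$ on the collar is comparable to $\|t^\sigma F_f\|_{L^p(dt/t)}$. For $0<c<N$, Schur's test shows that the kernel $(2^jt)^c(1+2^jt)^{-N}$ acts boundedly in both directions between $\ell^p$ and $L^p(dt/t)$. With $c=\sigma$, (7) gives the bound for $Q$.

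For $T$, we claim that
$$\|\Delta_jTf\|_p\lesssim\int_0^{t_0}(1+2^jt)^{-N}t^{r+k}F_f(t)\,dt.\tag{8}$$
For $k=0$ this follows from (6). Let $k\ge1$ and $h=2^{-j-1}t_0$. The part $t\ge h$ of the integral defining $Tf$ is handled by (6) with $l=k$, since $2^{-jk}\lesssim t^k$ there. For $t<h$ and $\tau\in[h,2h]$, Taylor's formula gives
$$\Big\|f_t-\sum_{l<k}\frac{(t-\tau)^l}{l!}\partial_\tau^lf_\tau\Big\|_p\lesssim\int_t^{2h}y^{k-1}F_f(y)\,dy.$$
Apply (6) with index $k-l$ to the $l$-th Taylor term, and with index $0$ to the remainder. This yields
$$\|\Delta_jQ_t^*(b_tf_t)\|_p\lesssim h^kF_f(\tau)+\int_t^{2h}y^{k-1}F_f(y)\,dy.$$
Average over $\tau$ and integrate against $t^rdt$ on $(0,h)$. Since $r>-1$, the result is at most $C\int_0^{2h}y^{r+k}F_f(y)\,dy$. This proves (8).

Multiply (8) by $2^{j(s+r+1)}$ and use Schur's test with $c=r+k+1-\sigma>0$. This gives the bound for $T$. The same Taylor argument with $h=t_0/2$, followed by Hölder's inequality, gives
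$$\int_0^{t_0}\|f_t\|_p\,t^rdt\lesssim\int_0^{t_0}t^{r+k}F_f(t)\,dt\lesssim\|f\|_X.$$
So $X\subset L^1(\omega)$, and the integral defining $Tf$ converges.

*The Lipschitz case.* Take an integer $k>\alpha$. By (7), $F_{Qu}(t)\lesssim t^{\alpha-k}\|u\|_{B^\alpha_\infty}$. The Hardy–Littlewood lemma then gives $\|Qu\|_{\Lambda_\alpha}\lesssim\|u\|_{B^\alpha_\infty}$. If $f\in\Lambda_\alpha$, the functions $f_t$ are bounded in $B^\alpha_\infty$. Integrating (6) with $l=\alpha$ gives $\|\Delta_jTf\|_\infty\lesssim2^{-j(\alpha+r+1)}\|f\|_{\Lambda_\alpha}$. ∎

Call $A\in\Psi^{2a}$ *positive* if it is elliptic and symmetric, and $\langle Au,u\rangle>0$ for all smooth $u\neq0$. Then $A^{-1}\in\Psi^{-2a}$, and $\langle u,w\rangle_A=\langle Au,w\rangle$ is an equivalent inner product on $H^a$. Let
$$Z=\{u\in\mathcal D'(M):Eu\text{ is holomorphic}\}.$$
Let $S_A$ be the projection of $H^a$ onto $Z\cap H^a$ that is orthogonal for $\langle\cdot,\cdot\rangle_A$. For $A=I$ this is the Szegő projection.

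**Lemma 2.** The operator $A_\omega=E^*\omega E$ is a positive element of $\Psi^{-r-1}$.

*Proof.* Modulo a smoothing operator, $A_\omega=\int_0^{t_0}E_t^*b_tE_t\,v(t)\,dt$. By (4), $t^NE_t^*b_tE_t$ is bounded in $\Psi^{-N}$ for every $N\ge0$. In particular, the kernels of $E_t^*b_tE_t$ are uniformly smooth off the diagonal.

In a chart, let $e_t$ and $g_t$ be the symbols of $E_t$ and $E_t^*b_tE_t$. The symbolic calculus gives
$$|\partial_x^\mu\partial_\xi^\nu g_t|\lesssim\langle\xi\rangle^{-|\nu|}(1+t\langle\xi\rangle)^{-N},\qquad
\big|g_t-b_t|e_t|^2\big|\lesssim\langle\xi\rangle^{-1}(1+t\langle\xi\rangle)^{-N}.$$
Since $\int_0^{t_0}(1+t\langle\xi\rangle)^{-N}t^rdt\lesssim\langle\xi\rangle^{-r-1}$, we get $A_\omega\in\Psi^{-r-1}$, with symbol
$$\int_0^{t_0}b_t|e_t|^2v(t)\,dt+O(\langle\xi\rangle^{-r-2}).$$
We have $e_0=1$ and $|\partial_te_t|\lesssim\langle\xi\rangle$. Hence $|e_t|\ge\frac12$ for $t\le c/\langle\xi\rangle$, and the integral is at least $c'\langle\xi\rangle^{-r-1}$. So $A_\omega$ is elliptic. Finally, $\langle A_\omega u,u\rangle=\|Eu\|^2_{L^2(\omega)}$. ∎

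**Lemma 3.** Let $W=A_\omega^{-1}E^*\omega$. The operators $E:B^s_p\to X$ and $W:X\to B^s_p$ are bounded. With $a=-(r+1)/2$,
$$P_\omega=E\,S_{A_\omega}W\ \text{ on }L^2(\omega),\qquad S_{A_\omega}=WP_\omega E\ \text{ on }H^a.\tag{9}$$

*Proof.* The bounds follow from Lemmas 1 and 2. Apply them to $X=L^2(\delta^r)$, for which $B^s_p=H^a$. Then $E$ is an isometry from $(H^a,\langle\cdot,\cdot\rangle_{A_\omega})$ into $L^2(\omega)$, and its adjoint is $W$. So it suffices to show that every holomorphic $f\in L^2(\omega)$ lies in $E(H^a)$.

By the mean value inequality, $f$ is bounded by a power of $1/\delta$. Thus $f=Eu$ with $u\in\mathcal D'(M)$. For smooth $\varphi$, the functions $E_t^*b_tE_t\varphi$ are bounded in $C^\infty(M)$, so integration in $t$ gives $\int f\,\overline{E\varphi}\,\omega\,dV=\langle u,A_\omega\varphi\rangle$. Hence $A_\omega u=E^*(\omega f)$, that is, $u=Wf\in H^a$. ∎

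## 4. Iterated commutators

Write $\operatorname{ad}_GT=[G,T]$. Let $\mathcal C$ be the set of operators $T$ such that, for every $N\ge0$ and all $G_i\in\Psi^{m_i}$,
$$\operatorname{ad}_{G_1}\cdots\operatorname{ad}_{G_N}T\quad\text{has order}\le m_1+\dots+m_N-N\varepsilon,$$
with uniform bounds when the $G_i$ range over bounded sets.

By the Leibniz rule, $\mathcal C$ is an algebra containing $\Psi^0$. It is invariant under $T\mapsto GTG^{-1}$ whenever $G\in\Psi^m$ and $G^{-1}\in\Psi^{-m}$.

**Proposition 4.** For $A_1=E^*E$, the operator $S_{A_1}$ extends to an element of $\mathcal C$ that projects $\mathcal D'(M)$ onto $Z$.

*Proof.* **Step 1: a first-order system on $M$.** By Seeley's theorem [Se], $A_1^{\mp1/2}\in\Psi^{\pm1/2}$. The operator $U=EA_1^{-1/2}$ is unitary from $L^2(M)$ onto the harmonic functions in $L^2(\Omega)$. For $s\ge0$ it identifies $H^s$ with the harmonic functions in $W^s(\Omega)$. Put
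$$d=(U^{-1}\partial_{\bar z_j}U)_{j=1}^n,\qquad \Pi=U^{-1}PU.$$
Then $d$ is a column of operators in $\Psi^1$, and $\Pi$ is the orthogonal projection of $L^2(M)$ onto $\ker d\cap L^2$. We have
$$S_{A_1}=A_1^{-1/2}\,\Pi\,A_1^{1/2},\qquad Z=A_1^{-1/2}\ker d.$$
So it suffices to show that $\Pi$ extends to an element of $\mathcal C$ projecting $\mathcal D'(M)$ onto $\ker d$.

By (5), for $s\ge0$ the operator $\Pi$ is bounded on $H^s$, and
$$u\in L^2,\quad\Pi u=0,\quad du\in H^s\quad\Longrightarrow\quad\|u\|_{H^{s+2\varepsilon}}\lesssim\|du\|_{H^s}.\tag{10}$$
In particular $d$, with its maximal domain in $L^2$, has closed range. Let $\Pi_1$ be the orthogonal projection onto $\ker d^*$. Define a bounded operator $K:(L^2)^n\to L^2$ by $dKf=(I-\Pi_1)f$ and $\Pi Kf=0$. Set
$$D=\begin{pmatrix}0&d^*\\d&0\end{pmatrix},\qquad
\Phi=\begin{pmatrix}\Pi&0\\0&\Pi_1\end{pmatrix},\qquad
R=\begin{pmatrix}0&K\\K^*&0\end{pmatrix}.$$
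Thus $\Phi$ projects onto the kernel of the self-adjoint operator $D$, and $R$ is the partial inverse of $D$. On smooth vectors,
$$DR=RD=I-\Phi,\qquad D\Phi=\Phi D=R\Phi=\Phi R=0.\tag{11}$$

**Step 2: an energy estimate of Kohn–Nirenberg type.** Let $y,\lambda\ge0$. We claim that
$$u\in H^{y+\lambda},\quad f\in H^y,\quad g\in H^{y-\lambda},\quad d^*du=d^*f+g\quad\Longrightarrow\quad du\in H^y.\tag{12}$$
Put $w=du-f$, so that $w\in H^{y-1}$ and $d^*w=g$. Let $G=J^y\chi(2^{-j}J)$ and $G_1=[G,d]$. These operators are smoothing. Uniformly in $j$, both are bounded in $\Psi^y$, and $[G_1,G]$ is bounded in $\Psi^{2y-1}$. From $G^2d=dG^2+2GG_1+[G_1,G]$ we obtain
$$\langle Gw,Gdu\rangle=\langle g,G^2u\rangle+2\langle Gw,G_1u\rangle+\langle w,[G_1,G]u\rangle.$$
The first and last terms on the right are bounded independently of $j$. So are $\|G_1u\|_2$ and $\|Gf\|_2$. Since $Gdu=Gw+Gf$, we get $\|Gw\|_2^2\le C(1+\|Gw\|_2)$. Letting $j\to\infty$ gives $w\in H^y$, which proves (12).

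**Step 3: $\Phi$ has order $\le0$ and $R$ has order $\le-\varepsilon$.** Let $s\ge0$.

If $f\in H^s$, then $u=Kf$ satisfies $\Pi u=0$ and $d^*du=d^*f$. By (12) with $\lambda=0$ and by (10), $u\in H^y$ implies $du\in H^y$ and $u\in H^{y+2\varepsilon}$, for $0\le y\le s$. Starting from $y=0$, finitely many steps give $Kf\in H^{s+2\varepsilon}$ and $\Pi_1f=f-du\in H^s$.

If $g\in H^s$, then $u=KK^*g$ satisfies $\Pi u=0$, $du=K^*g$ and $d^*du=(I-\Pi)g\in H^s$. The same iteration gives $u\in H^{s+2\varepsilon}$. Then (12) with $y=s+\varepsilon$ and $\lambda=\varepsilon$ gives $K^*g\in H^{s+\varepsilon}$.

By the closed graph theorem, $\Phi:H^s\to H^s$ and $R:H^s\to H^{s+\varepsilon}$ are bounded for $s\ge0$. Both operators are self-adjoint, so duality and interpolation give the same for all real $s$. The identities (11) extend by continuity to distributions. In particular, $\Pi$ projects $\mathcal D'(M)$ onto $\ker d$.

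**Step 4: commutators.** Let $G\in\Psi^m$ be scalar and write $T'=[G,T]$. Then $D'\in\Psi^m$. Taking commutators in (11) gives the usual perturbation formulas
$$\Phi'=-RD'\Phi-\Phi D'R,\qquad R'=-RD'R+R^2D'\Phi+\Phi D'R^2.\tag{13}$$
Indeed, $D\Phi=\Phi D=0$ gives $(I-\Phi)\Phi'=-RD'\Phi$ and $\Phi'(I-\Phi)=-\Phi D'R$. The two left sides add up to $\Phi'$ because $\Phi^2=\Phi$. Next, $DR=I-\Phi$ gives $(I-\Phi)R'=-RD'R-R\Phi'$, and $\Phi R=0$ gives $\Phi R'=-\Phi'R$. Adding these proves the second formula.

Assign degree $0$ to $\Phi$, degree $-\varepsilon$ to $R$, and degree $\mu$ to a matrix of operators in $\Psi^\mu$. By Step 3, a product of such factors has order at most its total degree. By (13) and the Leibniz rule, $\operatorname{ad}_G$ turns such a product into a sum of products whose total degree has increased by at most $m-\varepsilon$. Induction gives the required bounds for all iterated commutators of $\Phi$, uniformly over bounded sets. Hence $\Pi\in\mathcal C$. ∎

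**Lemma 5.** Let $T\in\mathcal C$ and $1\le p\le\infty$. For every $N$,
$$\|\Delta_iT\Delta_j\|_{p\to p}\lesssim_N2^{-N(i+j)}\qquad\text{if }|i-j|\ge3.\tag{14}$$
Moreover, the following are equivalent:

* (a) $\sup_{i,j}\|\Delta_iT\Delta_j\|_{p\to p}<\infty$;
* (b) $T$ is bounded on $B^s_p$ for every real $s$;
* (c) for some real $s$, $\|Tu\|_{B^s_p}\lesssim\|u\|_{B^s_p}$ for all smooth $u$.

*Proof.* Let $|i-j|\ge3$. For any operator $Y$ we have $\Delta_i[\widetilde\Delta_j,Y]\Delta_j=-\Delta_iY\Delta_j$. Hence, for every $L$,
$$\Delta_iT\Delta_j=(-1)^L\Delta_i\big(\operatorname{ad}_{\widetilde\Delta_j}^LT\big)\Delta_j.$$
If $L\varepsilon\ge2(N+n)$, the middle factor is bounded $H^{-N-n}\to H^{N+n}$ uniformly in $j$. By (3), $\Delta_j:L^p\to H^{-N-n}$ has norm $O(2^{-Nj})$, and $\Delta_i:H^{N+n}\to L^p$ has norm $O(2^{-Ni})$. This proves (14).

Now (a) implies (b), by (14) and the identity $\Delta_iTu=\sum_j(\Delta_iT\Delta_j)\widetilde\Delta_ju$. Clearly (b) implies (c). Applying (c) to $u=\Delta_jg$ gives $\|\Delta_iT\Delta_j\|_{p\to p}\lesssim2^{s(j-i)}$. Together with (14), this gives (a). ∎

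We call $T\in\mathcal C$ *$p$-regular* if these conditions hold.

## 5. Proof of Theorem A

**Proposition 6.** For every positive $A$, the operator $S_A$ extends to an element of $\mathcal C$ that projects $\mathcal D'(M)$ onto $Z$. Whether $S_A$ is $p$-regular does not depend on $A$.

*Proof.* Suppose the first assertion holds for a positive operator $A_0$, and put $S=S_{A_0}$. By Proposition 4, this is so for $A_0=A_1$. Orthogonality gives $S^*=A_0SA_0^{-1}$.

Let $A\in\Psi^{2a}$ be positive. On $(H^a,\langle\cdot,\cdot\rangle_A)$, the operator $S$ is a bounded projection onto $Z\cap H^a$. Its adjoint there is
$$S^\dagger=A^{-1}S^*A=GSG^{-1},\qquad G=A^{-1}A_0.$$
Thus $\Gamma=S^\dagger-S=[G,S]G^{-1}$ lies in $\mathcal C$, has order $\le-\varepsilon$, and is skew-adjoint for $\langle\cdot,\cdot\rangle_A$.

Since $S$ and $S_A$ have the same range in $H^a$, we have $S_AS=S$ and $SS_A=S_A$. The adjoint of the second identity is $S_AS^\dagger=S_A$. This gives the Kerzman–Stein identity
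$$S_A(I-\Gamma)=S.\tag{15}$$

If $u\in\mathcal D'(M)$ and $u=\Gamma u$, then $u$ is smooth, and so $u=0$ by skew-adjointness. Since $\Gamma$ is compact on each $H^s$, the operator $I-\Gamma$ is invertible on each $H^s$, with consistent inverses. Therefore, for every $L$,
$$S_A=\sum_{l=0}^{L-1}S\Gamma^l+S\Gamma^L(I-\Gamma)^{-1}.\tag{16}$$
The sum belongs to $\mathcal C$, and the remainder has order $\le-L\varepsilon$. Taking $L=N$ to estimate $N$-fold commutators shows that $S_A\in\mathcal C$. By (16), its range lies in $Z$. The identity $S_AS=S$ extends to distributions by density, so $S_A$ is the identity on $Z$. This proves the first assertion for all $A$.

Suppose now that $S$ is $p$-regular. Then $S$ and $GSG^{-1}$ are bounded on every $B^s_p$, and hence so is the sum in (16). If $L\varepsilon\ge2n$, the remainder is bounded on $B^s_p$ by (3). So $S_A$ is $p$-regular. By the first assertion, $A_0$ may be any positive operator. This proves the second assertion. ∎

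Define
$$I(\Omega)=\{p\in[1,\infty]:\text{ the Szegő projection }S_I\text{ is }p\text{-regular}\}.$$
By condition (a), self-adjointness and the Riesz–Thorin theorem, this is an interval containing $2$ and invariant under $p\mapsto p'$. In particular, $\infty\in I(\Omega)$ if and only if $I(\Omega)=[1,\infty]$.

**Parts 1 and 3.** By Lemmas 3 and 5, $P_\omega$ is bounded on $X$ if and only if $S_{A_\omega}$ is $p$-regular. By Proposition 6, this holds if and only if $p\in I(\Omega)$.

**Part 4.** The $\Delta_j$ are uniformly bounded on $L^p(M)$. So boundedness of $S_I$ on $L^p(M)$ implies condition (a).

**Part 2.** If $f$ is bounded and compactly supported, then $E^*(\omega f)$ is smooth. By (9) and Proposition 6, $P_\omega f\in C^\infty(\overline\Omega)$. If $P_\omega f\neq0$, the maximum principle shows that $|P_\omega f|\ge c>0$ near some boundary point.

Let $\beta\le-1$, and take a nonzero $f\in C_c^\infty(\Omega)$ with $f\ge0$. Then $\int(P_\omega f)\,\omega=\int f\omega>0$. Hence $P_\omega f\neq0$, and so $P_\omega f\notin L^p(\delta^\beta)$.

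Now let $\beta\ge p(r+k+1)-1$, and fix $z_0\in\Omega$. Let $\psi\in C_c^\infty(\Omega)$ be a radial bump function on a small ball about $z_0$, with integral $1$. Then $\kappa=P_\omega(\psi/\omega)$ is the reproducing kernel at $z_0$. It is nonzero and smooth on $\overline\Omega$. Choose a nonzero $\phi\in C_c^\infty(1,2)$ with $\phi\geq0$, and put
$$f_m=\kappa\sum_{j=1}^mj^{-1}2^{j(r+1)}\phi(-2^j\rho).$$
The summands have disjoint supports, so
$$\|f_m\|^p_{L^p_k(\delta^\beta)}\lesssim\sum_jj^{-p}\,2^{j(p(r+k+1)-\beta-1)}\lesssim1.$$
Since $|\kappa|\ge c$ near a boundary point, there is $j_0$ such that
$$P_\omega f_m(z_0)=\int f_m\bar\kappa\,\omega\,dV\gtrsim\sum_{j=j_0}^mj^{-1}\longrightarrow\infty.$$
Evaluation at $z_0$ is continuous on the holomorphic functions in $L^p(\delta^\beta)$. So $P_\omega$ is not bounded on $L^p_k(\delta^\beta)$. ∎

## 6. Proof of Theorem C

**Lemma 7.** If $T\in\mathcal C$ is $p$-regular and $\varphi\in C^\infty(M)$ is real, then $[\varphi,T]$ is compact on every $B^s_p$.

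*Proof.* Fix an integer $N$ with $N\varepsilon\ge2n+1$. Put $T_{ij}=\Delta_iT\Delta_j$ and
$$F(y)=e^{\sqrt{-1}\,y\varphi}\,T_{ij}\,e^{-\sqrt{-1}\,y\varphi},\qquad y\in\mathbb R.$$
All norms in this proof are operator norms on $L^p(M)$. We have $\|F(y)\|\lesssim1$.

Since $2^j\Delta_j$ is bounded in $\Psi^1$, the operator $2^j\operatorname{ad}_\varphi^NT_{ij}$ has order $\le1-N\varepsilon\le-2n$, uniformly in $i,j$. By (3), $\|F^{(N)}(y)\|\lesssim2^{-j}$. The Landau–Kolmogorov inequality now gives
$$\|[\varphi,T_{ij}]\|=\|F'(0)\|\lesssim(\sup\|F\|)^{1-1/N}(\sup\|F^{(N)}\|)^{1/N}\lesssim2^{-j/N}.$$

Next,
$$\Delta_i[\varphi,T]\Delta_j=[\varphi,T_{ij}]-[\varphi,\Delta_i]T\Delta_j-\Delta_iT[\varphi,\Delta_j].$$
By Lemma 5, $\|T\Delta_j\|+\|\Delta_iT\|\lesssim1$. Also $\|[\varphi,\Delta_j]\|\lesssim2^{-j/2}$ by (2), because $2^{j/2}[\varphi,\Delta_j]$ is bounded in $\Psi^{-1/2}$. Hence $\|\Delta_i[\varphi,T]\Delta_j\|\lesssim2^{-j/N}$ for $|i-j|\le2$. For the other pairs, apply (14) to $[\varphi,T]\in\mathcal C$. Thus $[\varphi,T]$ maps $B^s_p$ boundedly into $B_p^{s+1/N}$, and so it is compact on $B^s_p$. ∎

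Let $(X,p,s)$ be as in Section 3, and suppose $P_\omega$ is bounded on $X$. Write $A=A_\omega$ and $T=S_AA^{-1}$. The formula $P_\omega=ETE^*\omega$ defines $P_\omega$ on all of $X$.

**Smooth multipliers.** Let $h\in C^\infty(\overline\Omega)$ be real. Put $\varphi=h|_M$ and $Q=hE-E\varphi$. Then
$$Q_t=(h_t-h_0)E_t+[\varphi,E_t].$$
Since $h_t-h_0$ is $t$ times a smooth function, $Q$ is a Poisson operator of order $-1$. We have
$$[h,P_\omega]=QTE^*\omega+E[\varphi,S_A]A^{-1}E^*\omega+ES_A[\varphi,A^{-1}]E^*\omega-ETQ^*\omega.$$
The second term is compact on $X$ by Lemma 7. By Lemma 1, each of the other terms factors through a compact inclusion $B_p^{y+1}\subset B_p^y$. So $[h,P_\omega]$ is compact on $X$. Since $2\in I(\Omega)$, it is also compact on $Y=L^2(\omega)$.

**The multiplier $\theta$.** The function $\theta$ is a limit of smooth real functions in $C^k(\overline\Omega)$, respectively in $\Lambda_\alpha$. These norms dominate the multiplier norms on $X$ and on $Y$, and $1/\theta$ is also a multiplier. Hence
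$$\Gamma=\theta^{-1}P_\omega\theta-P_\omega=\theta^{-1}[P_\omega,\theta]$$
is compact on $X$ and on $Y$. It is therefore compact on $X\cap Y$ with the sum norm.

In $L^2(\theta\omega)$, the adjoint of $P_\omega$ is $\theta^{-1}P_\omega\theta$. So $\Gamma$ is skew-adjoint there, $I-\Gamma$ is invertible on $Y$, and as in (15),
$$P_{\theta\omega}=P_\omega(I-\Gamma)^{-1}\quad\text{on }Y.$$
Being injective, $I-\Gamma$ is invertible on $X\cap Y$ by the Fredholm alternative. Let $X_0$ be the closure of $X\cap Y$ in $X$. On $X_0$, the operator $I-\Gamma$ is Fredholm of index zero and has dense range, so it is invertible. Thus $\|P_{\theta\omega}f\|_X\lesssim\|f\|_X$ for $f\in X\cap Y$. ∎

## 7. Proof of Theorem D

The domain is an asymmetric variant of Herbort's example [He]. Testing a projection on monomials is a familiar device; see [Do, Ze].

The defining polynomial is a sum of squared moduli of monomials. It is plurisubharmonic and proper, and its radial derivative is positive away from $0$. So $\Omega_*$ is a bounded pseudoconvex domain with smooth real-analytic boundary. Such a domain is of finite type [DF, DA].

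Let $2<p<\infty$, and suppose $P$ is bounded on $L^p(\Omega_*)$ with norm $C$. For a monomial $e=z^\nu$, the average $f\mapsto\int_{\mathbb T^n}f(\zeta z)\zeta^{-\nu}d\zeta$ is a contraction on $L^p$. It sends $Pf$ to $\langle f,e\rangle e/\|e\|_2^2$. Testing on the bounded function $f=e|e|^{p'-2}$ gives
$$\|e\|_p\,\|e\|_{p'}\le C\|e\|_2^2.\tag{17}$$

Take $e=z_2z_3^m$ with $m$ large. Put $x=|z_1|^2$, $y=|z_2|^2$ and $H(x,y)=x^4+xy^2+y^4$. For fixed $q\geq1$, integration in $z_3,\dots,z_n$ gives
$$\|e\|_q^q=\frac{\pi^n}{\prod_{l=1}^{n-2}(mq/2+l)}\,V_q\asymp m^{2-n}V_q,$$
where
$$V_q=\iint_{x,y>0,\ H<1}y^{q/2}(1-H)^{mq/2+n-2}\,dx\,dy.$$

For $q=2$, use $(1-H)^{m+n-2}\le e^{-m(x^4+xy^2)}$ and integrate in $x$:
$$V_2\lesssim\int_0^1y\,\min\Big(m^{-1/4},\frac1{my^2}\Big)\,dy\lesssim\frac{\log m}{m}.$$

For the lower bounds, note that $H\le3/m$ on both rectangles
$$[0,m^{-1/2}]\times[0,m^{-1/4}]\qquad\text{and}\qquad[0,m^{-1/4}]\times[0,m^{-3/8}].$$
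On them, $(1-H)^{mq/2+n-2}$ is bounded below independently of $m$. Using the first rectangle for $q=p$ and the second for $q=p'$ gives
$$V_p\gtrsim m^{-1-(p-2)/8},\qquad V_{p'}\gtrsim m^{-1+3(2-p')/16}.$$

Put $\tau=\frac12-\frac1p=\frac1{p'}-\frac12>0$. Then
$$\frac{\|e\|_p\|e\|_{p'}}{\|e\|_2^2}\asymp\frac{V_p^{1/p}\,V_{p'}^{1/p'}}{V_2}\gtrsim\frac{m^{-1/p-\tau/4}\;m^{-1/p'+3\tau/8}}{m^{-1}\log m}=\frac{m^{\tau/8}}{\log m}.$$
This tends to infinity, contradicting (17).

So $I(\Omega_*)$ contains no $p\in(2,\infty)$. Since it is an interval containing $2$ and invariant under $p\mapsto p'$, it equals $\{2\}$. The remaining assertions follow from Theorem A, together with interpolation against $L^2$ for $L^1(\Omega_*)$ and $L^\infty(\Omega_*)$. ∎
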